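\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\cA{\mathcal{A}}
\def\cR{\mathcal{R}}
\def\cU{\mathcal{U}}
\def\su{\mathfrak{su}(2)}
\def\conn{\mathbin{\#}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rank}{rank}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\gen}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\title{Simply-connected 4-manifolds with no tame spine}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct infinitely many smooth, compact $4$-manifolds homotopy equivalent to $S^2$ that have no spine even in the topological category, with arbitrary cone points allowed. This answers a question of Hayden and Piccirillo. We also show that a regular fiber of a Seifert homology sphere other than $S^3$ is not topologically homology concordant to any knot in $S^3$. The obstruction is a count of flat connections that requires no smooth structure.
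\end{abstract}

\maketitle

\section{Introduction}

A surface in a topological $4$-manifold is \emph{tame} if it is locally flat away from finitely many interior points, near each of which it is modeled topologically on the cone on a smooth knot in $S^3$. If $X$ is a compact $4$-manifold homotopy equivalent to $S^2$, a \emph{tame spine} of $X$ is a tame sphere whose inclusion is a homotopy equivalence. A piecewise-linear (PL) spine, for any smooth structure on $X$, is tame.

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $n$ be a nonzero integer with at least three distinct prime factors. There are infinitely many smooth, compact $4$-manifolds that are homotopy equivalent to $S^2$, have intersection form $(n)$, and admit no tame spine.
\end{theorem}

In higher dimensions, simply-connected manifolds always have codimension-$2$ PL spines, by Cappell and Shaneson \cite{CS}. Levine and Lidman \cite{LL} used Heegaard Floer homology to find $4$-manifolds homotopy equivalent to $S^2$ with no PL spine, solving \cite[Problem 4.25]{Kirby}. Kim and Ruberman \cite{KR} then showed that their main family of examples does have tame spines. Hayden and Piccirillo \cite{HP} gave examples with no PL spine for every intersection form, but these have locally flat spines. They asked whether a compact topological $4$-manifold homotopy equivalent to $S^2$ can fail to have a tame spine. Theorem \ref{thm:main} shows that it can.

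The obstruction also applies to knots and to surfaces of higher genus. Two knots in homology spheres are \emph{topologically homology concordant} if they cobound a locally flat annulus in a topological homology cobordism.

\begin{theorem}\label{thm:knots}
Let $J$ be a regular fiber of the Seifert homology sphere $\Sigma(a_1,\dots,a_k)$, where $k\ge3$ and all $a_j\ge2$.
\begin{enumerate}
\item The knot $J$ bounds no tame disk in any topological homology ball. In particular, it is not topologically homology concordant to any knot in $S^3$.
\item If $k=2g+3$ and the $a_j$ are primes that are at least $6g+3$, then every tame oriented surface bounded by $J$ in a topological homology ball has genus greater than $g$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:genus}
For every $g$, there is a compact topological $4$-manifold homotopy equivalent to $S^2$ in which every tame surface representing a generator of $H_2$ has genus greater than $g$.
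\end{theorem}

In the smooth category, knots with properties (1) and (2) were found by Levine \cite{Levine} and by Hom, Stoffregen, and Zhou \cite{HSZ}, respectively. Davis \cite{Davis1,Davis2} proved that every knot in a homology sphere is equivalent to a knot in $S^3$ modulo any term of the solvable or Whitney tower filtration. He conjectured that a topological concordance always exists \cite[Conjecture 1.1]{Davis2}; Theorem \ref{thm:knots} disproves this.

We do not determine the full range of $n$ in Theorem \ref{thm:main}. A tame spine always exists when $n=\pm1$ (Remark \ref{rmk:range}). Proposition \ref{prop:zero} gives examples with $n=0$; these conflict with a published statement, as explained in Remark \ref{rmk:LV}. We leave open the case of one or two prime factors, and we say nothing about wild spheres.

The proof consists of an obstruction, which depends only on the boundary, and a construction, which adapts that of \cite{LL}. The obstruction counts reducible connections as the ends of a $1$-dimensional moduli space, following Fintushel and Stern \cite{FS}; see also \cite{Matic,Ruberman}. The signs we count are those in Howie's proof that a free product of three nontrivial cyclic groups is not normally generated by one element \cite{Howie}. The new step is to build the moduli space on a topological manifold. This is possible at energy zero, where the anti-self-duality equation can be replaced by half of the flatness equations on a finite complex. The idea of discarding half of a system of isotropic equations comes from the work of Borisov and Joyce \cite{BJ} and Oh and Thomas \cite{OT} on Calabi--Yau fourfolds. Deformations of representations also appear, in a different way, in the recent counterexample to disk embedding \cite{OpenAI}, which we do not use.

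\section{Obstruction}

We first fix some notation.

\begin{convention}
Unless stated otherwise, $3$- and $4$-manifolds are compact, oriented, and topological, and surfaces are connected and oriented. For a flat orthogonal bundle $V$ over a $4$-manifold $M$, let $h^i$ and $h^i_\partial$ be the real dimensions of $H^i(M;V)$ and $H^i(\partial M;V)$. Let $b^\pm$ be the dimensions of maximal positive and negative definite subspaces for the cup product form on $H^2(M,\partial M;V)$. The radical of this form is the kernel of the map to $H^2(M;V)$. Poincar\'e duality and the exact sequence of the pair, truncated at the image of that map, give
\begin{equation}\label{eq:euler}
\rank_\R(V)\,\chi(M)=2(h^0-h^1)+b^++b^-+h^1_\partial-h^0_\partial .
\end{equation}
\end{convention}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:obstruction}
Let $X$ be a $4$-manifold with $H_*(X)\cong H_*(S^2)$ and intersection form $(n)$, where $n\neq0$. Suppose that $\partial X=Y_1\conn\cdots\conn Y_k$ with $k=2g+3$, and that
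\begin{equation}\label{eq:primes}
\text{each $\abs{H_1(Y_j)}$ has a prime factor $p_j$, with $p_j\ge 6g+3$ if $g>0$.}
\end{equation}
Then no tame surface of genus at most $g$ represents a generator of $H_2(X)$.
\end{theorem}

Since $H_1(\partial X)\cong\Z/n$ is cyclic, the orders $\abs{H_1(Y_j)}$ are pairwise coprime and the $p_j$ are distinct.

\subsection{Flat connections}

Let $M$ be a connected $4$-manifold, let $\Gamma=\pi_1(M)$, and fix a character $\delta\colon\Gamma\to U(1)$. For a connected subspace $Z\subset M$, let $R(Z)$ be the space of homomorphisms $\pi_1(Z)\to U(2)$ with determinant $\delta$. The group $SO(3)=PU(2)$ acts on it by conjugation. We write $\ad\rho$ for the flat $\su$-bundle associated to $\rho$. Near $\rho$, the space $R(Z)$ lies in a smooth manifold whose tangent space is the space of cocycles $Z^1(\pi_1(Z);\ad\rho)$ \cite{Weil}.

A \emph{boundary condition} is a choice, for each component $Z$ of $\partial M$, of an invariant open subset of $R(Z)$ which is a smooth manifold with tangent space $Z^1(\pi_1(Z);\ad\rho)$ at each point $\rho$. Fix one, and let $\cR\subset R(M)$ be the set of representations that satisfy it.

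\begin{proposition}\label{prop:model}
Suppose that $\cR$ is compact. There are a smooth $SO(3)$-manifold $\cU\supset\cR$, an equivariant vector bundle $\xi\to\cU$, and a smooth equivariant section $s$ with $s^{-1}(0)=\cR$, with the following properties.
\begin{enumerate}
\item At $\rho\in\cR$, the kernel of $Ds$ is $Z^1(\Gamma;\ad\rho)$, and its cokernel is isomorphic to a maximal positive subspace of $H^2(M,\partial M;\ad\rho)$. Both $T_\rho\,\cU$ and $\xi_\rho$ embed in sums of copies of $\su$. These statements hold equivariantly for the stabilizer of $\rho$.
\item For $\gamma\in\Gamma$, the function $\rho\mapsto\rho(\gamma)$ extends to a smooth equivariant map $A\mapsto A(\gamma)$ from $\cU$ to $U(2)$, with determinant $\delta(\gamma)$.
\item Suppose that multiplication by a character $\tau\colon\Gamma\to\{\pm1\}$ preserves the boundary condition. Then it extends to an involution of $\cU$ and $\xi$ that commutes with $SO(3)$, preserves $s$, and multiplies $A(\gamma)$ by $\tau(\gamma)$.
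\end{enumerate}
\end{proposition}

To construct these, choose a finite simplicial pair $(P,P')$ homotopy equivalent to $(M,\partial M)$ \cite{West}, and a relative $4$-cycle $z$ representing the fundamental class. Order the vertices, and choose a maximal tree in $P$ containing a maximal tree of each component of $P'$. Each edge then determines an element of $\Gamma$.

A \emph{connection} $A$ assigns to each edge $e$ a matrix $A_e\in U(2)$ with determinant $\delta(e)$, with $A_e=1$ on the tree. On a triangle with ordered vertices $0,1,2$, put
\[
\Omega_{012}=A_{01}A_{12}A_{02}^{-1}\in SU(2),\qquad F_{012}=\tfrac12(\Omega_{012}-\Omega_{012}^{-1})\in\su .
\]
Call $A$ \emph{flat} if every $\Omega$ is $1$. The flat connections are the points of $R(M)$. Let $\cA$ be the set of connections that are flat on $P'$ and satisfy the boundary condition. It is the product of the manifolds in the boundary condition with some copies of $S^3$, and it is open in a real algebraic set. Its flat elements form $\cR$. We regard $F$ as a polynomial map
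\[
F\colon\cA\to C:=C^2(P,P';\su).
\]

Fix an invariant inner product on $\su$, and hence on cochains. For any connection $A$, define
\begin{align*}
(d_Aa)_{0\dots p+1}&=\Ad(A_{01})\,a_{1\dots p+1}+\sum_{j\ge1}(-1)^ja_{0\dots\hat\jmath\dots p+1},\\
(a\cup_Ab)_{0\dots p+q}&=\gen{a_{0\dots p},\,\Ad(A_{0p})\,b_{p\dots p+q}},
\end{align*}
and let $Q_A(\phi)=(\phi\cup_A\phi)(z)$, a quadratic form on $C$. When $A$ is flat, these are the usual coboundary and cup product with local coefficients.

If $A(t)$ is a path of connections and $a_e=\dot A_eA_e^{-1}$, then
\begin{equation}\label{eq:variation}
\dot\Omega_{012}\,\Omega_{012}^{-1}=a_{01}+\Ad(A_{01})\,a_{12}-\Ad(\Omega_{012})\,a_{02}.
\end{equation}
At a flat connection $\rho$, the tangent space $T_\rho\cA$ consists of the $1$-cochains that vanish on the tree and restrict to cocycles on $P'$. By \eqref{eq:variation}, the derivative of $F$ there is $d_\rho$.

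The next lemma replaces the Chern--Weil formula for the energy.

\begin{lemma}\label{lemma:isotropic}
Let $A(t)$ be a real analytic path in $\cA$ with $A(0)=\rho$ flat. If $F(A(t))=t^r\phi+O(t^{r+1})$ with $r\ge1$, then $d_\rho\phi=0$ and $Q_\rho(\phi)=0$.
\end{lemma}

\begin{proof}
We have $\Omega=1+F+O(t^{2r})$. Thus $A(t)$ is flat modulo $t^r$, and it defines a local system of modules over $\Lambda=\R[t]/(t^r)$ with an invariant $\Lambda$-valued pairing. Over $\Lambda$, the operators $d=d_{A(t)}$ and $\cup=\cup_{A(t)}$ satisfy the Leibniz rule.

On each tetrahedron there is an identity
\[
\Omega_{012}\,\Omega_{023}=(A_{01}\Omega_{123}A_{01}^{-1})\,\Omega_{013},
\]
which gives $d_{A(t)}F=O(t^{2r})$. Hence $\Phi=t^{-r}F$ is a relative cocycle over $\Lambda$. It reduces to $\phi$ modulo $t$, so $d_\rho\phi=0$.

Reducing \eqref{eq:variation} modulo $t^r$ gives $da=rt^{r-1}\phi$. Therefore, in $\Lambda$,
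\[
rt^{r-1}Q_\rho(\phi)=(da\cup\Phi)(z)=(a\cup\Phi)(\partial z)=0,
\]
since $\partial z$ lies in $P'$, where $\Phi$ vanishes. Thus $Q_\rho(\phi)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:model}]
For $\rho\in\cR$, let $Z_\rho\subset C$ be the kernel of $d_\rho$, and let $D_\rho=d_\rho(T_\rho\cA)$. Every $1$-cochain differs by a coboundary from one that vanishes on the tree. So $D_\rho$ consists of the relative cocycles that are coboundaries on $P$, and it is the radical of $Q_\rho$ on $Z_\rho$. The kernel of $d_\rho$ on $T_\rho\cA$ is $Z^1(\Gamma;\ad\rho)$, of dimension $3-h^0+h^1$. Hence
\[
\dim Z_\rho=\dim\cA-(3-h^0+h^1)+b^++b^-.
\]

Let $\nu^\pm(\rho)$ be the largest dimension of a subspace $V\subset C$ such that $\pm Q_\rho$ is positive definite on $V\cap Z_\rho$. Then
\[
\nu^\pm=\dim C-\dim Z_\rho+b^\pm=\dim C-\dim\cA+3-h^0+h^1-b^\mp .
\]
We claim that $\nu^\pm$ are locally constant on $\cR$. For $V$ as above, compactness of the unit sphere in $V$ shows that $\pm Q_\rho+\kappa\abs{d_\rho(\cdot)}^2$ is positive definite on $V$ for large $\kappa$. This persists when $\rho$ is perturbed, so both $\nu^\pm$ are lower semicontinuous. On the other hand,
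\[
h^1_\partial-h^0_\partial=\sum_{Z\subset\partial M}\bigl(\dim Z^1(\pi_1(Z);\ad\rho)-3\bigr)
\]
is locally constant, by the definition of a boundary condition. By \eqref{eq:euler}, so is $\nu^++\nu^-$. The claim follows.

Consider the quadratic forms
\[
B_A(\phi)=Q_A(\phi)-\kappa\abs{d_A\phi}^2
\]
on $C$. Since $\cR$ is compact, we can fix $\kappa$ so large that $B_\rho$ has at least $\nu^-(\rho)$ negative eigenvalues for every $\rho\in\cR$. It cannot have more, by the definition of $\nu^-$. The number of negative eigenvalues is thus locally constant on $\cR$, and so they are all less than $-c$ for some $c>0$.

Choose an invariant open neighborhood $\cU$ of $\cR$ in $\cA$ on which $-c$ is not an eigenvalue of $B_A$ and every $\Omega$ has positive trace. Let $N_A\subset C$ be the sum of the eigenspaces of $B_A$ with eigenvalue less than $-c$. These subspaces form a smooth equivariant bundle. Put $\xi_A=C/N_A$, and let $s(A)$ be the image of $F(A)$.

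If $A\in\cU$ is a zero of $s$ that is not flat, then $F(A)$ is a nonzero element of $N_A$, so
\begin{equation}\label{eq:bad}
B_A(F(A))+c\abs{F(A)}^2<0.
\end{equation}
Suppose that solutions of this polynomial inequality accumulate at some $\rho\in\cR$. By the curve selection lemma \cite[Lemma 3.1]{Milnor}, there is a real analytic path $A(t)$ in $\cA$ with $A(0)=\rho$ that satisfies \eqref{eq:bad} for $t>0$. The leading coefficient $\phi\ne0$ of $F(A(t))$ then satisfies $B_\rho(\phi)\le-c\abs{\phi}^2$. But $B_\rho(\phi)=0$ by Lemma \ref{lemma:isotropic}, a contradiction. After shrinking $\cU$, we therefore have $s^{-1}(0)=\cR$.

The derivative of $s$ at $\rho$ is the composition $T_\rho\cA\to D_\rho\to C/N_\rho$. The form $Q_\rho$ is negative definite on $N_\rho\cap Z_\rho$. Since $\dim N_\rho=\nu^-(\rho)$, this intersection has dimension exactly $b^-$, and $N_\rho+Z_\rho=C$. Moreover, $N_\rho\cap D_\rho=0$. So $Ds$ has kernel $Z^1(\Gamma;\ad\rho)$ and cokernel $Z_\rho/(D_\rho+N_\rho\cap Z_\rho)$. This proves (1).

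For (2), take the product of the matrices along an edge loop representing $\gamma$. For (3), multiply each $A_e$ by $\tau(e)$. This changes neither $\Ad(A_e)$ nor $\Omega$, and we may choose $\cU$ to be invariant.
\end{proof}

\subsection{Counting reducibles}

Let $T\subset SO(3)$ be the image of the diagonal matrices. The following is the counting argument of \cite{FS}, in finite dimensions.

\begin{lemma}\label{lemma:parity}
Let $G$ be $SO(3)$ or $SO(3)\times\Z/2$. Let $s$ be a smooth equivariant section, with compact zero set, of a $G$-vector bundle $\xi\to\cU$ with $\dim\cU-\rank\xi=4$. Suppose that $G$ acts freely on the zero set apart from finitely many orbits. Suppose that each of these contains a point with stabilizer $T$, at which $T$ acts on the tangent space and on the fiber with weights in $\{0,\pm1\}$, and at which $Ds$ is an isomorphism on $T$-invariant vectors. Then the number of these orbits is even.
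\end{lemma}

\begin{proof}
At such a point, write a slice as $V_0\oplus V_1$ and the fiber as $\xi_0\oplus\xi_1$. Here $T$ acts trivially on $V_0$ and $\xi_0$, and by complex multiplication on $V_1$ and $\xi_1$. The orbit is $2$-dimensional and $Ds\colon V_0\to\xi_0$ is an isomorphism, so $\dim_\C V_1=\dim_\C\xi_1+1$.

Using an invariant cutoff function with small support, replace $s$ near the origin by the direct sum of $Ds|_{V_0}$ and a complex linear surjection $V_1\to\xi_1$. The new section has no zeros on $V_0-\{0\}$ near the origin, and $T$ acts freely off $V_0$. Thus the zero set is still compact and has the same exceptional orbits. Near each of them, its quotient by $G$ is the half-line $\C/T$.

The rest of the zero set lies in a compact subset of the free locus. There we can perturb $s$ equivariantly to be transverse to zero. The quotient of the resulting zero set is a compact $1$-manifold whose boundary points are the exceptional orbits.
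\end{proof}

We also need a standard fact about prime-order covers.

\begin{lemma}\label{lemma:cover}
Let $H$ be a finitely generated group with $H_1(H)$ finite cyclic, and let $H'$ be a normal subgroup of prime index $p$. Then $H_1(H')$ is finite. If an element of $H'$ has order prime to $p$ in $H_1(H)$, then it has order prime to $p$ in $H_1(H')$.
\end{lemma}

\begin{proof}
For each $m$, the group $H/[H',H'](H')^{p^m}$ is a finite $p$-group with cyclic abelianization. It is therefore cyclic, and so is a quotient of $H_1(H)$. It contains $H_1(H')\otimes\Z/p^m$. Letting $m$ grow gives both statements.
\end{proof}

\begin{proposition}\label{prop:limit}
Let $k=2g+3$, and let $Y_1,\dots,Y_k$ be closed connected $3$-manifolds satisfying \eqref{eq:primes}. Let $M$ be a connected $4$-manifold with
\[
\partial M=Y_1\sqcup -Y_1\sqcup\dots\sqcup Y_k\sqcup -Y_k\sqcup(S_{2g}\times S^1),
\]
where $S_{2g}$ is the closed surface of genus $2g$. Let $\mu\in\pi_1(M)$ be the class of the $S^1$ factor. Assume that:
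\begin{enumerate}
\item[(a)] $H_1(M)$ is finite and generated by $\mu$, and the maps to it from $\bigoplus_jH_1(Y_j)$ and $\bigoplus_jH_1(-Y_j)$ are isomorphisms;
\item[(b)] $\chi(M)=-4$, and $b^+=b^-$ for every flat Hermitian line bundle on $M$.
\end{enumerate}
Then there are representations $\rho_m\colon\pi_1(M)\to U(2)$, all with the same determinant and with $\rho_m(\mu)$ not scalar, that converge to a representation $\rho$ which is scalar on $\mu$ but not on $\pi_1(Y_1)$.
\end{proposition}

\begin{proof}
\emph{Step 1: angles.} We choose $\theta_j\in(0,\pi)\cap(\pi/p_j)\Z$. For a sequence of signs $\epsilon=(\epsilon_2,\dots,\epsilon_k)$, write
\[
\theta_\epsilon=\theta_1+\epsilon_2\theta_2+\dots+\epsilon_k\theta_k .
\]

In the \emph{odd case}, where every $p_j$ is odd, order the primes decreasingly and put $\theta_j=\pi/p_j$ for $j\ge2$. Then $\sigma=\theta_3+\dots+\theta_k$ is at most $\pi/3$. The interval
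\[
\bigl(\sigma-\theta_2,\ \min\{\sigma+\theta_2,\ \pi-\sigma-\theta_2\}\bigr)
\]
has length $\min\{2\theta_2,\pi-2\sigma\}>\pi/p_1$, so we can choose $\theta_1$ in it. Every $\theta_\epsilon$ then lies in $(0,\pi)$, except when all the signs are negative, in which case it lies in $(-\pi,0)$. Thus $\sin\theta_\epsilon<0$ for exactly one $\epsilon$.

In the \emph{even case}, we have $g=0$ and, say, $p_1=2$. Put $\theta_1=\pi/2$. For $j=2,3$, put $\theta_j=\pi(p_j\pm1)/2p_j$, with the sign chosen so that $e^{i\theta_j}$ has odd order. Then $\sin\theta_\epsilon=\cos(\epsilon_2\theta_2+\epsilon_3\theta_3)$, and
\[
\cos(\theta_2+\theta_3)\cos(\theta_2-\theta_3)=\cos^2\theta_2-\sin^2\theta_3<0.
\]
Thus $\sin\theta_\epsilon<0$ for exactly one pair $\{\epsilon,-\epsilon\}$.

\emph{Step 2: the boundary condition.} Let $\alpha_j$ be the character of $H_1(M)$ with $\alpha_j(\mu)=e^{2i\theta_j}$. It has order $p_j$, and it is nontrivial on $\pm Y_l$ exactly when $l=j$. Put $\delta=\alpha_1\cdots\alpha_k$.

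On $\pm Y_j$, take the conjugacy class of $\alpha_j\oplus1$. By Lemma \ref{lemma:cover}, the cover of $\pm Y_j$ defined by $\alpha_j$ is a rational homology sphere, so $H^1(\pm Y_j;\ad(\alpha_j\oplus1))=0$. The conjugacy class is therefore open in $R(\pm Y_j)$ and has the required tangent space.

On $S_{2g}\times S^1$, take the representations for which $\mu$ is not scalar. Each has image in the maximal torus containing the image of $\mu$, so they form a manifold of dimension $4g+3$. The adjoint bundle is the sum of $\R$ and a line bundle with nontrivial holonomy along $\mu$. That line bundle is acyclic, so the space of cocycles also has dimension $(4g+1)+2$.

We thus have a boundary condition. The conditions on $\pm Y_j$ are closed and $R(M)$ is compact, so it suffices to prove that $\cR$ is not compact. Assume that it is, and take $\cU,\xi,s$ from Proposition \ref{prop:model}.

\emph{Step 3: the reducibles.} By (a), each reducible element of $\cR$ is conjugate to exactly one of
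\[
\rho_\epsilon=\Bigl(\alpha_1\prod_{\epsilon_j=1}\alpha_j\Bigr)\oplus\Bigl(\prod_{\epsilon_j=-1}\alpha_j\Bigr).
\]
Its stabilizer in $SO(3)$ is $T$. We have $\ad\rho_\epsilon=\R\oplus V_\epsilon$, where $V_\epsilon$ is the line bundle with holonomy $\alpha_1\prod_{j\ge2}\alpha_j^{\epsilon_j}$.

For the summand $\R$, we have $h^0=1$, $h^1=0$, $h^1_\partial=4g+1$, and $h^0_\partial=2k+1=4g+7$. So \eqref{eq:euler} gives $b^+=b^-=0$. Hence $Ds$ is an isomorphism on $T$-invariant vectors. For $V_\epsilon$, we have $h^0=h^0_\partial=h^1_\partial=0$, so \eqref{eq:euler} and (b) give $h^1-b^+=4$. By Proposition \ref{prop:model}(1), $\dim\cU-\rank\xi=2+4=6$ near $\rho_\epsilon$. Discard the components of $\cU$ on which this number is not $6$.

\emph{Step 4: opposite axes.} Let $x$ be a loop in $Y_1$ whose homology class is the $H_1(Y_1)$-component of $\mu$. For $A\in\cU$, put
\[
\hat x=e^{-i\theta_1}A(x),\qquad \hat\mu=e^{-i(\theta_1+\dots+\theta_k)}A(\mu).
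\]
These lie in $SU(2)$, and after shrinking $\cU$, neither is ever $\pm1$. View them as unit quaternions, and let $u$ and $v$ be the unit vectors in the directions of their imaginary parts. At $\rho_\epsilon$ we have
\[
\hat x=\operatorname{diag}(e^{i\theta_1},e^{-i\theta_1}),\qquad\hat\mu=\operatorname{diag}(e^{i\theta_\epsilon},e^{-i\theta_\epsilon}).
\]
So $v=-u$ at $\rho_\epsilon$ exactly when $\sin\theta_\epsilon<0$.

Over the open set where $\gen{u,v}<0$, consider the section $s'=(s,u\times v)$ of $\xi\oplus u^\perp$. Its zeros are the zeros of $s$ at which $v=-u$, and these form a compact set. The dimension of the base exceeds the rank by $4$. At $\rho_\epsilon$, the circle $T$ acts on $u^\perp$ with weight $\pm1$, so the local hypotheses of Lemma \ref{lemma:parity} hold there.

In the odd case, take $G=SO(3)$. It acts freely on irreducible representations, and by Step 1 the zero set of $s'$ contains exactly one reducible orbit. This contradicts Lemma \ref{lemma:parity}.

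In the even case, take $G=SO(3)\times\Z/2$, where the second factor acts by $\tau=\alpha_1$. Multiplication by $\tau$ preserves the boundary condition and negates both $u$ and $v$. Letting it act trivially on the fibers of $u^\perp$ makes $s'$ equivariant. Since $\tau\rho_\epsilon$ is conjugate to $\rho_{-\epsilon}$, there is again exactly one reducible $G$-orbit of zeros, and its stabilizer is $T$. To obtain the same contradiction, we must check that $G$ acts freely on the irreducible zeros.

Otherwise, there is a zero $\rho$ with $\tau\rho=h\rho h^{-1}$ for some $h\in U(2)$. Then $\rho(x)$ and $\rho(\mu)$ are traceless, so $\hat\mu=v=-u=-\hat x$. Hence $\rho(\mu x^{-1})$ is the scalar $-e^{i(\theta_2+\theta_3)}$, which has even order. On the other hand, $h$ is not scalar and commutes with $\rho(\ker\tau)$, so $\rho$ is abelian on $\ker\tau$. The element $\mu x^{-1}\in\ker\tau$ has odd order in $H_1(M)$, and therefore in $H_1(\ker\tau)$, by Lemma \ref{lemma:cover}. So $\rho(\mu x^{-1})$ has odd order, which is impossible.
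\end{proof}

\subsection{Tame surfaces}

\begin{proof}[Proof of Theorem \ref{thm:obstruction}]
Suppose that a tame surface $S$ represents a generator. We may assume that it lies in the interior of $X$ and, after adding trivial handles, that it has genus $g$. Away from its cone points, $S$ has a normal bundle \cite[Section 9.3]{FQ}. Joining the cone neighborhoods along arcs in $S$, we obtain a neighborhood
\[
N=B^4\cup(S^\circ\times D^2),
\]
where $S^\circ$ is the once-punctured surface, attached along a knot $K\subset S^3$ with framing $n$. Let $E_K$ be the exterior of $K$, with meridian $\mu$ and longitude $\lambda$. Then $\partial N=E_K\cup(S^\circ\times S^1)$, with the $S^1$ factor glued to $\mu$ and $\partial S^\circ$ glued to $\mu^n\lambda$.

Let $W=X-\operatorname{int}N$, so that $\chi(W)=2g$. The map $H_2(X)\to H_2(X,W)\cong\Z$ is multiplication by $n$, so $H_1(W)\cong\Z/n$, generated by $\mu$. Also,
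\[
H_1(W,\partial X)\cong H^3(W,\partial N)\cong H^3(X,N)=0,
\]
because $H_3(X,N)=0$ and $H_2(X,N)\cong H_1(N)$ is free. Hence $H_1(\partial X)\to H_1(W)$ is an isomorphism.

Attach $k-1$ three-handles to $W$ along the connected sum spheres in $\partial X$, and call the result $W_0$. Put
\[
M=W_0\cup_{E_K}-W_0 .
\]
Then $\partial M$ is as in Proposition \ref{prop:limit}, and (a) holds by the Mayer--Vietoris sequence. We have $\chi(M)=2(2g-(k-1))=-4$. The reflection of $M$ reverses orientation and acts trivially on $H_1(M)$, so it preserves every flat line bundle and interchanges $b^+$ and $b^-$. Thus (b) holds, and we obtain representations $\rho_m\to\rho$.

Since $\mu$ normally generates $\pi_1(E_K)$, the restriction of $\rho$ to $E_K$ is scalar. Its space of cocycles is then $H^1(E_K;\R^3)$, of dimension $3$. The abelian representations form a $3$-manifold in $R(E_K)$ through this point, so they fill a neighborhood of it. Hence $\rho_m(\lambda)=1$ for large $m$.

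Since $\rho_m(\mu)$ is not scalar, $\rho_m$ is abelian on $S^\circ\times S^1$, and so it kills $\partial S^\circ=\mu^n\lambda$. Thus $\rho_m(\mu)^n=1$ for large $m$. The two eigenvalues of $\rho_m(\mu)$ are then distinct $\abs{n}$th roots of unity, so these matrices cannot converge to a scalar. This is a contradiction.
\end{proof}

\begin{remark}
Gluing a knot trace to a homology cobordism, we see from Theorem \ref{thm:obstruction} that a connected sum of three rational homology spheres, each with $H_1\neq0$, is never topologically homology cobordant to integral surgery on a knot in $S^3$. Three summands are needed, since $pq$-surgery on the $(p,q)$ torus knot is a sum of two lens spaces.
\end{remark}

\section{Construction}

We now produce manifolds to which Theorem \ref{thm:obstruction} applies. Levine and Lidman \cite{LL} attach a $2$-handle to a thickened, punctured Brieskorn sphere. We do the same with a sum of two lens spaces.

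\begin{proposition}\label{prop:examples}
Let $a,b,c>1$ be pairwise coprime. There is a smooth, compact $4$-manifold $X$, homotopy equivalent to $S^2$ and with intersection form $(abc)$, whose boundary is a connected sum of three manifolds with first homology of orders $a$, $b$, and $c$.
\end{proposition}

\begin{proof}
Choose integers $u,v$ with $ub+va=c$. Then $u$ is prime to $a$ and $v$ is prime to $b$. So there are lens spaces $L_a$ and $L_b$ whose fundamental groups have generators $x$ and $y$ with self-linking numbers $u/a$ and $v/b$ modulo $\Z$. Let $\gamma$ be a knot in $Y=L_a\conn L_b$ representing $xy$. Its self-linking number is $c/ab$ modulo $\Z$, so it has a framing whose pushoff has rational linking number $c/ab$ with $\gamma$.

Let $X$ be obtained from $(Y-\operatorname{int}B^3)\times[0,1]$ by attaching a $2$-handle along $\gamma\times\{1\}$ with this framing. Then
\[
\pi_1(X)=\gen{x,y\mid x^a,\ y^b,\ xy}=1.
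\]
Also $H_3(X)=0$, and $H_2(X)\cong\Z$ is generated by a class that runs $ab$ times over the handle. Thus $X$ is homotopy equivalent to $S^2$, and the generator has square $(ab)^2\cdot c/ab=abc$. The boundary is $-L_a\conn-L_b\conn Y'$, where $Y'$ is the result of the surgery on $\gamma$. Since $\abs{H_1(\partial X)}=abc$, we have $\abs{H_1(Y')}=c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $\abs{n}=abc$ with $a,b,c>1$ pairwise coprime. Take $X$ from Proposition \ref{prop:examples}, reversing its orientation if $n<0$. By Theorem \ref{thm:obstruction} with $g=0$, it has no tame spine.

The same holds for the boundary connected sum of $X$ with any number of copies of a Mazur manifold, since the new homology sphere summands of the boundary can be absorbed into $Y'$. These manifolds are distinguished by the number of prime summands of their boundaries.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{thm:knots} and \ref{thm:genus}]
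Surgery on the regular fiber $J$, with the framing given by nearby fibers, yields a connected sum of lens spaces of orders $a_1,\dots,a_k$. Given a homology ball $\Delta$ bounded by $\Sigma(a_1,\dots,a_k)$, attach a $2$-handle along $J$ with this framing. The result $X$ has the homology of $S^2$, and its boundary is that connected sum. A tame surface in $\Delta$ bounded by $J$, together with the core of the handle, is a tame surface of the same genus representing a generator of $H_2(X)$.

Part (2) of Theorem \ref{thm:knots} now follows from Theorem \ref{thm:obstruction}. So does the first statement of part (1), after grouping the lens spaces into three summands. A homology concordance from $J$ to a knot in $S^3$ would give a tame disk in a homology ball, by coning off the $S^3$ end.

For Theorem \ref{thm:genus}, choose the $a_j$ as in part (2) and take $\Delta$ to be contractible, as we may by Freedman \cite{Freedman}. Then $X$ is homotopy equivalent to $S^2$.
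\end{proof}

We turn to the intersection form $(0)$, where the argument uses simple connectivity. Let $\Sigma=\Sigma(a,b,c)$, with $a,b,c>1$, bound a smooth contractible manifold $\Delta$. For instance, $\Sigma(3,3m+1,3m+2)$ bounds a Mazur-type manifold for every $m\ge1$ \cite{CH}. Let $\nu J$ be a tubular neighborhood of a regular fiber, and put
\[
X_0=\Delta\cup_{\nu J}-\Delta .
\]
This is a smooth manifold homotopy equivalent to $S^2$. Its boundary is the double $DE$ of the exterior $E$ of $J$. Since $b_1(DE)=1$, its intersection form is $(0)$.

\begin{proposition}\label{prop:zero}
The manifold $X_0$ has no tame spine.
\end{proposition}

\begin{proof}
Suppose that it has one, with neighborhood $N$ and meridian $\mu$ as in the proof of Theorem \ref{thm:obstruction}. Then $W=X_0-\operatorname{int}N$ is a homology cobordism from $DE$ to $\partial N$. Since $X_0$ is simply-connected, $\mu$ normally generates $\pi_1(W)$. It therefore normally generates the fundamental group of $DW=W\cup_{\partial N}-W$.

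Let $Y=Y_1\conn Y_2\conn Y_3$ be the sum of lens spaces obtained by the surgery on $J$ used above. Then $E\subset Y$, and $DE$ is the boundary of $E\times[\frac13,\frac23]$ in $Y\times[0,1]$. Cut $Y\times[0,1]$ along $DE$ and insert $DW$. By the Mayer--Vietoris sequence, the result is a homology cobordism from $Y$ to $Y$ whose first homology is generated by $\mu$.

Now attach two $3$-handles at each end to separate the summands, and remove a neighborhood $S^1\times B^3$ of $\mu$. Call the result $M$. It has $\chi(M)=-4$ and satisfies hypothesis (a) of Proposition \ref{prop:limit} with $g=0$. For any flat line bundle, the twisted signatures of $W$ and $-W$ cancel, while those of $Y\times[0,1]$, the $3$-handle cobordisms, and $S^1\times B^3$ vanish. By Novikov additivity, (b) holds as well.

We obtain a representation that is scalar on $\mu$ but not on $\pi_1(Y_1)$. Being scalar on $\mu$, it is scalar on $\pi_1(DW)$, and hence on $\pi_1(E\times\{\frac13\})$. But this group surjects onto $\pi_1(Y\times\{0\})$, which is a contradiction.
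\end{proof}

\begin{remark}\label{rmk:LV}
When $\Delta$ is of Mazur type, its double is $S^4$, so $X_0$ embeds smoothly in $S^4$. Proposition \ref{prop:zero} is therefore incompatible with a theorem of Liem and Venema \cite{LV}, quoted in \cite{HP}. That theorem states that every second homology class of a compact, simply-connected, smooth $4$-dimensional submanifold of $S^4$ is represented by a locally flat sphere. We have not examined their proof and have not located the source of the discrepancy. None of our arguments relies on \cite{LV}.
\end{remark}

\begin{remark}\label{rmk:range}
Some restriction on $n$ is necessary. If $X$ is homotopy equivalent to $S^2$ and $n=\pm1$, then $X$ is determined up to homeomorphism by its boundary, its intersection form, and its Kirby--Siebenmann invariant \cite{Freedman,Boyer}. Both values of the invariant are realized by gluing a simply-connected homology cobordism to the $\pm1$-trace of the unknot or of a trefoil. So $X$ has a tame spine.

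When $\abs{n}$ has one or two prime factors, the boundary cannot have three summands with nontrivial first homology, and Theorem \ref{thm:obstruction} does not apply. We do not know whether a tame spine always exists in that case.
\end{remark}

\end{document}
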